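\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Hbar}{\overline{\mathbb H}{}}
\newcommand{\Isom}{\operatorname{Isom}}

\title{Finitely generated Kleinian groups that are topologically\\ but not quasiconformally conjugate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 4$ we construct an uncountable family of topologically conjugate, finitely generated Kleinian groups acting on $\HH^n$, each with injectivity radius bounded below. We prove that every quasiconformal conjugacy class meets the family in a countable set. So the rigidity given by the ending lamination theorem in dimension three fails in all higher dimensions, even without parabolics.
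\end{abstract}

\section{Introduction}

We call a subgroup $\Gamma$ of $\Isom^+(\HH^n)$ {\em Kleinian} if it is discrete.
Such a group acts on the sphere at infinity $S^{n-1}$ and on its limit set $\Lambda(\Gamma)$.
This paper concerns how much of the geometry of $\Gamma$ is determined by the topology of these actions.

\begin{definition}
	Two Kleinian groups $\Gamma,\Gamma'$ are {\em topologically conjugate} if $f\Gamma f^{-1}=\Gamma'$ for some homeomorphism $f$ of $S^{n-1}$.
	They are {\em quasiconformally conjugate} if $f$ can be chosen quasiconformal.
	They are {\em quasisymmetrically conjugate on their limit sets} if some quasisymmetric homeomorphism $\Lambda(\Gamma)\to\Lambda(\Gamma')$ is equivariant with respect to an isomorphism $\Gamma\to\Gamma'$.
\end{definition}

The second condition implies the other two.
It holds whenever the quotient manifolds are bi-Lipschitz homeomorphic.

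Isomorphic torsion-free convex cocompact groups are quasisymmetrically conjugate on their limit sets in every dimension \cite{tukia}.
Geometrically infinite groups are much harder.
For $n=3$, topologically conjugate, finitely generated, torsion-free, non-abelian Kleinian groups are quasiconformally conjugate.
For freely indecomposable groups with injectivity radius bounded below, this is due to Minsky \cite{minsky} and Ohshika \cite{ohshika}.
The general case is the rigidity theorem that Brock, Canary and Minsky derive from the ending lamination theorem \cite{bcm}.
This form of the theorem makes sense in any dimension, and in \cite[Section 6]{kapovich} Kapovich asks whether it holds there.

For $n\geq4$, parabolics give an obstruction that is already present in cyclic groups: a screw parabolic is topologically, but not quasiconformally, conjugate to a translation \cite{kim}.
The substance of the question therefore lies with groups without parabolics, where to our knowledge it has remained open.
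We will ask for more, namely that the action on $\HH^n$ is uniformly proper in the sense of \cite{coulonosin}.
For a torsion-free Kleinian group, this says that the translation lengths of non-trivial elements have a positive lower bound.
Equivalently, the injectivity radius of the quotient is bounded below.
In particular, there are no parabolics.

Our main result answers the question in the negative.

\begin{theorem}\label{mainthm}
	Let $n\geq 4$.
	There is a family of Kleinian groups $\Gamma_c<\Isom^+(\HH^n)$, indexed by an interval $(0,b_0]$, with the following properties.
	\begin{enumerate}
		\item Each $\Gamma_c$ is a free product of two closed surface groups and acts uniformly properly on $\HH^n$.
		\item Any two of the groups are conjugate by a homeomorphism of $\HH^n\cup S^{n-1}$.
		\item Any given Kleinian group is quasisymmetrically conjugate on limit sets to $\Gamma_c$ for at most countably many $c$.
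	\end{enumerate}
	In particular, a single topological conjugacy class contains uncountably many quasiconformal conjugacy classes.
\end{theorem}

Thus the manifolds $\HH^n/\Gamma_c$ are all homeomorphic, but they have no bi-Lipschitz model that depends only on the topological action at infinity.
In dimension five, a shorter argument gives examples that are closed surface groups.

\begin{theorem}\label{surfacethm}
	There are uncountably many closed surface groups in $\Isom^+(\HH^5)$, each acting uniformly properly, such that any two are topologically conjugate and no two are quasiconformally conjugate.
\end{theorem}

The strategy comes from Kropholler and Vankov \cite{kv}.
They take a finitely generated kernel of a map from a hyperbolic group to $\Z$, with distinguished words at each height of the infinite cyclic cover.
They then alter the cover in ways that do not respect the deck translation, while keeping finite generation and uniform properness.
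The orders of the distinguished words record the alteration, and a counting argument going back to Leary \cite{leary} gives uncountably many groups.

Here the abstract group stays fixed, and translation lengths take the place of orders.
We take two copies of the cyclic cover of a fibred $3$-manifold and join them along a line that runs through all heights.
Bending one copy changes the speed at which the line climbs in that copy, so the two height functions drift apart.
The topological action records only the endpoints of the line, whereas the translation lengths record the drift.

Several ingredients are classical.
We use Thurston's fibration of a cover of the dodecahedral orbifold \cite{sullivan}, an explicit case of bending \cite{jm}, and Klein's combination theorem \cite{maskit}.
For other recent work on geometrically infinite groups in higher dimensions, see the ending currents of Minsky and Wang \cite{minskywang} and the groups without Cannon--Thurston maps of Dular \cite{dular} and Ray \cite{ray}.

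All of our examples have non-empty domain of discontinuity, so they leave the following open.

\begin{question}
	Suppose two finitely generated Kleinian groups have limit set $S^{n-1}$, where $n\geq4$, and are topologically conjugate. Are they conjugate in $\Isom(\HH^n)$?
\end{question}

Section 2 describes a family of actions of the right-angled dodecahedral group on $\HH^n$.
Section 3 finds a surface subgroup on which these actions are conjugate by homeomorphisms that fix a half-space pointwise.
In Section 4 we combine two such actions to define $\Gamma_c$ and build the topological conjugacies.
Section 5 gives a necessary condition for quasisymmetric conjugacy and finishes the proof of Theorem \ref{mainthm}.
Section 6 proves Theorem \ref{surfacethm}.

\section{A construction of a family of reflection groups}

Fix $n\geq 4$.
We use the closed upper half-space model $\Hbar^n=\{x\in\R^n\mid x_n\geq0\}\cup\{\infty\}$.
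Diameters are measured in the chordal metric.
The distance between two subsets means the hyperbolic distance between their intersections with $\HH^n$.
A family of sets is {\em null} if, for each $\varepsilon>0$, only finitely many members have diameter greater than $\varepsilon$.
Put
$$C=\{x\in\Hbar^n\smallsetminus\{\infty\}\mid x_3>|x|/2\},\qquad U=\Hbar^n\smallsetminus C .$$
So $C$ is an open cone, and $U$ is a compact set containing $0$ and $\infty$.

Let $\Delta$ be the graph with vertices $d^-$, $d^+$ and $s_j$ for $j\in\Z/10\Z$, and with the following edges:
\begin{enumerate}
	\item $s_j$ is joined to $s_{j\pm1}$ and to $s_{j\pm2}$.
	\item $d^-$ is joined to $s_j$ for $j$ even.
	\item $d^+$ is joined to $s_j$ for $j$ odd.
\end{enumerate}
This is the $1$-skeleton of an icosahedron, with $d^-$ opposite to $d^+$.
Let $W$ be the right-angled Coxeter group on $\Delta$, and let $A=\langle d^-,d^+\rangle$, an infinite dihedral group.

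For small $b>0$, define positive numbers $a,r,z$ and points $p_j$ by
$$a=2\sinh\tfrac b2,\qquad r^2=a^2\left(1-\cos\tfrac{2\pi}5\right),\qquad z^2=1-a^2\cos\tfrac{2\pi}5,$$
$$p_j=\left(a\cos\tfrac{\pi j}5,\ a\sin\tfrac{\pi j}5,\ z,\ 0,\dots,0\right).$$
We assign a closed hyperbolic half-space in $\Hbar^n$ to each vertex of $\Delta$.
To $d^-$ we assign $\{|x|\leq1\}$, and to $d^+$ we assign $\{|x|\geq e^b\}\cup\{\infty\}$.
To $s_j$ we assign a half-ball $B_j(b)$.
It has centre $p_j$ and radius $r$ if $j$ is even, and centre $e^bp_j$ and radius $e^br$ if $j$ is odd.

\begin{proposition}\label{prop:balls}
	There is $b_0>0$ such that the following hold for $0<b\leq b_0$.
	The half-spaces of adjacent vertices have orthogonal boundaries.
	The half-spaces of distinct non-adjacent vertices are disjoint in $\Hbar^n$.
	Each $B_j(b)$ lies in $C$.
\end{proposition}
\begin{proof}
	Two spheres are orthogonal when the squared distance between their centres is the sum of their squared radii.
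	We have $|p_j|^2=1+r^2$ and $|p_j-p_{j+2}|^2=2r^2$.
	This deals with all edges except those from $s_j$ to $s_{j\pm1}$.
	Since $\cos\frac\pi5-\cos\frac{2\pi}5=\frac12$, we have $p_j\cdot p_{j\pm1}=1+a^2/2=\cosh b$.
	Hence
	$$|p_j-e^bp_{j\pm1}|^2=(1+e^{2b})(1+r^2)-2e^b\cosh b=r^2+e^{2b}r^2,$$
	which deals with the remaining edges.

	As $b\to0$, the half-balls shrink to the point $(0,0,1,0,\dots,0)$ of $C$.
	Move this point to the origin and rescale by $1/b$.
	The half-spaces of $d^-$ and $d^+$ converge to $\{x_3\leq0\}$ and $\{x_3\geq1\}$.
	The centre of $B_j(b)$ converges to $(\cos\frac{\pi j}5,\sin\frac{\pi j}5,\epsilon_j,0,\dots,0)$, where $\epsilon_j\in\{0,1\}$ is the parity of $j$.
	Its radius converges to $(1-\cos\frac{2\pi}5)^{1/2}<0.84$.
	In the limit, the centres for non-adjacent $s_i,s_j$ are at Euclidean distance $2\sin\frac{2\pi}5>1.9$ or $\sqrt5$.
	Each centre is at Euclidean distance $1$ from the half-space of the non-adjacent vertex $d^\pm$.
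	So all these pairs are disjoint for small $b$.
	The half-spaces of $d^-$ and $d^+$ are disjoint for every $b>0$.
\end{proof}

From now on, the parameters $b,c,c'$ lie in $(0,b_0]$.
Let $\rho_b\colon W\to\Isom(\HH^n)$ send each generator to the reflection in the boundary of its half-space.
Let $P_b$ be the closure in $\Hbar^n$ of the complement of the twelve half-spaces.
It is a compact subset of the shell $\Sigma_b=\{1\leq|x|\leq e^b\}$, and it contains $U\cap\Sigma_b$.

A polyhedron whose faces meet at right angles is a strict fundamental domain for the group generated by the reflections in its faces, and this group is the corresponding right-angled Coxeter group \cite{vinberg}.
In our case, the faces through any point of $P_b$, including a point at infinity, are pairwise orthogonal.
So each point of $P_b$ has a neighbourhood covered by finitely many translates of $P_b$.
We conclude:

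\begin{corollary}\label{cor:cc}
	The representation $\rho_b$ is discrete, faithful and convex cocompact.
	If $\Lambda_b$ is its limit set, then $P_b$ is a compact strict fundamental domain for the action on $\Hbar^n\smallsetminus\Lambda_b$.
\end{corollary}

The group $\rho_b(A)$ preserves each ray from the origin, so it preserves $U$ and $C$.
It acts on $\Hbar^n\smallsetminus\{0,\infty\}$ with fundamental domain $\Sigma_b$.

\begin{lemma}\label{lem:cone}
	If $w\in W\smallsetminus A$, then $\rho_b(w)U\subset C$.
	The sets $\rho_b(w)U$, for $wA\in W/A$, are pairwise disjoint and form a null family.
\end{lemma}
\begin{proof}
	We omit $\rho_b$ from the notation.
	Let $K$ be the kernel of the retraction $W\to A$ that kills every $s_j$.
	Then $K$ is the reflection group of the polyhedron $AP_b$, which is bounded by the $A$-translates of the half-balls $B_j(b)$.
	A non-trivial element of a reflection group moves the fundamental polyhedron to the far side of one of its walls.
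	So each $k\in K\smallsetminus\{1\}$ maps $AP_b$ into one of these closed half-balls, and they all lie in $C$.
	As $U$ lies in the closure of $AP_b$, we get $kU\subset C$.
	Every $w\notin A$ lies in $kA$ for such a $k$.
	This gives the first claim, and disjointness follows from it.

	Now take a sequence of distinct cosets $w_iA$ and a point $o\in\HH^n$.
	Choose the representatives so that $w_i^{-1}o\in\Sigma_b$.
	After passing to a subsequence, $w_i^{-1}o$ converges to a point $\xi\in\Lambda_b\cap\Sigma_b$.
	By the convergence property of M\"obius transformations, a further subsequence of the $w_i$ converges to a constant, uniformly on compact subsets of $\Hbar^n\smallsetminus\{\xi\}$.
	We have $\xi\notin U$, since $U\cap\Sigma_b\subset P_b$.
	So the diameter of $w_iU$ tends to $0$ along this subsequence, which proves that the family is null.
\end{proof}

Next we compare the actions for two parameters.

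\begin{proposition}\label{prop:conjW}
	For all $b,c$ there is a homeomorphism $f$ of $\Hbar^n$ such that $f\rho_b(w)=\rho_c(w)f$ for all $w\in W$, and
	$$f(x)=|x|^{c/b-1}x\qquad\text{for all }x\in U\smallsetminus\{0,\infty\}.$$
\end{proposition}
\begin{proof}
	For $t$ between $b$ and $c$, let $q_t(x)=|x|^{t/b-1}x$.
	This map preserves $C$, takes $\Sigma_b$ diffeomorphically to $\Sigma_t$, and conjugates $\rho_b|_A$ to $\rho_t|_A$.

	Pull back the hemispheres bounding the $B_j(t)$ by $q_t$.
	We get ten hypersurfaces in $\Sigma_b$, which vary smoothly with $t$ and stay in a compact subset of $C$.
	At any point, the hypersurfaces and the boundary faces of $\Sigma_b$ through that point have linearly independent normals, because their images under $q_t$ are pairwise orthogonal.
	So locally there is a time-dependent vector field which is tangent to the faces of $\Sigma_b$ and whose flow follows the hypersurfaces.
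	These conditions are preserved by convex combinations.
	A partition of unity therefore gives such a field on all of $\Sigma_b$, with support in $C$.
	Composing its flow from time $b$ to time $c$ with $q_c$, we obtain a homeomorphism $P_b\to P_c$.
	It takes each face to the corresponding face and equals $q_c$ on $U\cap\Sigma_b$.

	By Corollary \ref{cor:cc}, this extends to an equivariant homeomorphism $f\colon\Hbar^n\smallsetminus\Lambda_b\to\Hbar^n\smallsetminus\Lambda_c$.
	Equivariance under $A$ shows that $f=q_c$ on $U\smallsetminus\{0,\infty\}$.

	Since $\rho_b$ is convex cocompact, $\Lambda_b$ is equivariantly identified with the Gromov boundary $\partial W$.
	A sequence of translates $\rho_b(w_i)P_b$ converges to $\xi\in\Lambda_b$ exactly when $w_i\to\xi$ in $W\cup\partial W$.
	The same holds for $\rho_c$.
	Hence the identifications $\Lambda_b\cong\partial W\cong\Lambda_c$ extend $f$ to a continuous bijection of $\Hbar^n$, which is a homeomorphism by compactness.
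\end{proof}

\section{A finitely generated kernel}

Let $G=[W,W]$.
This is a torsion-free subgroup of finite index, and its elements have even length.
We have $G\cap A=\langle g\rangle$, where $g=(d^+d^-)^2$.
Note that
$$\rho_b(g)x=e^{4b}x .$$

We need a fibration in which $g$ changes the height.
Thurston's example \cite{sullivan} has this property, and we recall it in order to check this.

\begin{proposition}\label{prop:fibre}
	There is a homomorphism $\chi\colon G\to\Z$ with $\chi(g)\neq0$ whose kernel $N$ is the fundamental group of a closed orientable surface of genus at least two.
	In particular, $N\cap A=\{1\}$.
\end{proposition}
\begin{proof}
	Let $Q=[0,1]^3$, with coordinates $y_i$ indexed modulo $3$.
	Bisect the two faces on which $y_i$ is constant along the segments $y_{i+2}=\frac12$.
	The midpoint of each edge of $Q$ is an endpoint of exactly one of the six segments.
	So $\partial Q$ is divided into twelve pentagons in the pattern of a dodecahedron.
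	We label the pentagons by the vertices of $\Delta$, respecting adjacency.

	Sending each generator to the Euclidean reflection in the face of $Q$ containing its pentagon defines a homomorphism $\pi\colon W\to\Isom(\R^3)$.
	The image of $G$ consists of integer translations.
	Let $\chi(w)$ be the sum of the coordinates of the translation $\pi(w)$.
	The pentagons of $d^-$ and $d^+$ lie in opposite faces of $Q$, so $\chi(g)=\pm4$.

	Identify $Q$ with the compact right-angled dodecahedron in $\HH^3$.
	Then $M=\HH^3/G$ is a closed orientable hyperbolic $3$-manifold.
	The identity map of $Q$ extends to a $\pi$-equivariant map $\HH^3\to\R^3$.
	This map is a local homeomorphism away from the translates of the six segments.
	Along those translates it has the local form $(\zeta,t)\mapsto(\zeta^2,t)$, where $\zeta\in\mathbb C$ and $t$ is one of the coordinates $y_i$.
	In these charts, the pullback of $y_1+y_2+y_3$ has no critical points.
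	It therefore descends to a submersion $M\to\R/\Z$ inducing $\chi$.
	As $M$ is compact, this submersion is a fibre bundle, and $N$ is the fundamental group of a component of a fibre.
	The genus is at least two since $M$ is hyperbolic.
\end{proof}

Define closed half-spaces in $\Hbar^n$ by
$$E_1=\{x_3\leq0\}\cup\{\infty\},\qquad E_2=\{x_3\geq0\}\cup\{\infty\},$$
and let $\Pi=E_1\cap E_2$.
Thus $E_1\subset U$ and $C\subset E_2$.

If $b\neq c$, then no conjugacy from $\rho_b$ to $\rho_c$ can fix $E_1$ pointwise, because $g$ acts on $E_1$ by different dilations.
This obstruction disappears once we restrict to $N$.
To see this we use an elementary lemma.

\begin{lemma}\label{lem:patch}
	Let $f$ be a homeomorphism of $\Hbar^n$, and let $K_1,K_2,\dots$ be a null family of pairwise disjoint compact sets.
	Let $f_i\colon K_i\to f(K_i)$ be homeomorphisms that agree with $f$ on the frontier of $K_i$ in $\Hbar^n$.
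	Then the map that equals $f_i$ on each $K_i$, and equals $f$ elsewhere, is a homeomorphism.
\end{lemma}
\begin{proof}
	The new map is a bijection.
	Making only the first $m$ replacements gives a continuous map.
	The family $f(K_i)$ is null by uniform continuity of $f$, so these maps converge uniformly to the new map as $m\to\infty$.
	Hence it is a continuous bijection of a compact metric space.
\end{proof}

\begin{proposition}\label{prop:conjN}
	For all $b,c$ there is a homeomorphism $f_{b,c}$ of $\Hbar^n$ which is the identity on $E_1$ and satisfies $f_{b,c}\,\rho_b(w)=\rho_c(w)f_{b,c}$ for all $w\in N$.
\end{proposition}
\begin{proof}
	Let $f$ be given by Proposition \ref{prop:conjW}.
	Choose a continuous function $p\colon[-1,\frac12]\to(0,\infty)$ with $p=1$ on $[-1,0]$ and $p(\frac12)=c/b$.
	Define a homeomorphism $v$ of $U$ by fixing $0$ and $\infty$ and setting
	$$v(x)=|x|^{p(x_3/|x|)-1}x .$$
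	It is the identity on $E_1$, and it agrees with $f$ on the frontier of $U$.

	Since $N\cap A=\{1\}$, Lemma \ref{lem:cone} shows that the sets $\rho_b(w)U$, for $w\in N$, are disjoint and form a null family.
	On $\rho_b(w)U$, replace $f$ by $\rho_c(w)\,v\,\rho_b(w)^{-1}$.
	The result is $N$-equivariant, and it is a homeomorphism by Lemma \ref{lem:patch}.
\end{proof}

\section{Free products and uncountably many conjugate groups}

Let $H=N_1*N_2$, where $N_1$ and $N_2$ are copies of $N$.
Let $\iota$ be the reflection in $\Pi$.
For $c\in(0,b_0]$, define $\sigma_c\colon H\to\Isom^+(\HH^n)$ by
$$\sigma_c(w)=\rho_{b_0}(w)\quad\text{for }w\in N_1,\qquad\qquad\sigma_c(w)=\iota\,\rho_c(w)\,\iota\quad\text{for }w\in N_2 .$$
Put $\Gamma_c=\sigma_c(H)$.

A point $x\in C\cap\HH^n$ satisfies $\sinh d(x,\Pi)=x_3/x_n>\frac12$.
Let $\delta>0$ be given by $\sinh\delta=\frac12$.
By Lemma \ref{lem:cone} and Proposition \ref{prop:fibre}, every $w\in N_i\smallsetminus\{1\}$ satisfies
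\begin{equation}\label{eq:pingpong}
	\sigma_c(w)E_i\subset E_{3-i}\smallsetminus\Pi\qquad\text{and}\qquad d(\sigma_c(w)E_i,\,E_i)\geq\delta .
\end{equation}
For a reduced word $\gamma=w_1\cdots w_k$ in the free product, with $k\geq1$ and $w_k\in N_i$, put $|\gamma|=k$ and
$$E_c(\gamma)=\sigma_c(\gamma)E_i .$$
This is a half-space bounded by $\sigma_c(\gamma)\Pi$.

\begin{lemma}\label{lem:nested}
	If $\gamma w$ is reduced of length $|\gamma|+1$, then $E_c(\gamma w)\subset E_c(\gamma)$.
	For each $k$, the half-spaces $E_c(\gamma)$ with $|\gamma|=k$ are pairwise disjoint, form a null family, and have distance at least $k\delta$ from $\Pi$.
	Their diameters tend to $0$ uniformly as $k\to\infty$.
\end{lemma}
\begin{proof}
	Apply $\sigma_c(\gamma)$ to \eqref{eq:pingpong}.
	We find that $E_c(\gamma w)$ lies in $E_c(\gamma)$, at distance at least $\delta$ from its boundary.
	Also by \eqref{eq:pingpong}, the half-spaces $\sigma_c(w)E_i$ for $w\in N_i$ are disjoint and pairwise at distance at least $\delta$.
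	By induction, the half-spaces with $|\gamma|=k$ are disjoint, pairwise at distance at least $\delta$, and at distance at least $k\delta$ from $\Pi$.

	Fix $o\in\Pi\cap\HH^n$.
	A ball about $o$ meets only finitely many members of a family of sets that are pairwise $\delta$ apart.
	The diameter of a half-space tends to $0$ as its distance from $o$ tends to infinity.
	The remaining claims follow.
\end{proof}

Write $\ell(\phi)=\lim_{m\to\infty}d(o,\phi^mo)/m$ for the translation length of an isometry $\phi$.
Every point of $\HH^n$ is moved by at least $\ell(\phi)$.

\begin{proposition}\label{prop:uniform}
	For each $c$ there is $\varepsilon>0$ such that $\ell(\sigma_c(\gamma))\geq\varepsilon$ for all $\gamma\in H\smallsetminus\{1\}$.
	Hence $\sigma_c$ is discrete and faithful, and $\Gamma_c$ acts uniformly properly on $\HH^n$.
\end{proposition}
\begin{proof}
	The groups $\rho_{b_0}(G)$ and $\rho_c(G)$ are torsion-free and convex cocompact.
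	This gives a positive lower bound for the non-trivial elements that are conjugate into $N_1$ or $N_2$.
	Any other element is conjugate to a cyclically reduced word $\gamma$ with $|\gamma|\geq2$.
	For $o\in\Pi\cap\HH^n$ we have $\sigma_c(\gamma^m)o\in E_c(\gamma^m)$ and $|\gamma^m|=m|\gamma|$.
	So Lemma \ref{lem:nested} gives $\ell(\sigma_c(\gamma))\geq2\delta$.
\end{proof}

\begin{theorem}\label{thm:top}
	For all $c,c'$ there is a homeomorphism $F$ of $\Hbar^n$ with $F\sigma_c(\gamma)=\sigma_{c'}(\gamma)F$ for all $\gamma\in H$.
\end{theorem}
\begin{proof}
	Write $\sigma=\sigma_c$ and $\sigma'=\sigma_{c'}$.
	Let $f_1$ be the identity, and let $f_2=\iota f_{c,c'}\iota$, where $f_{c,c'}$ comes from Proposition \ref{prop:conjN}.
	Then $f_i$ conjugates $\sigma|_{N_i}$ to $\sigma'|_{N_i}$ and is the identity on $E_i$.
	So it restricts to a homeomorphism of $E_{3-i}$ that fixes $\Pi$ pointwise.
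	Moreover,
	\begin{equation}\label{eq:mobius}
		f_i=\sigma'(w)\sigma(w)^{-1}\quad\text{on }\sigma(w)E_i,\qquad\text{for all }w\in N_i .
	\end{equation}

	We define homeomorphisms $F_k$ such that $F_k=\sigma'(\gamma)\sigma(\gamma)^{-1}$ on $E_c(\gamma)$ whenever $|\gamma|=k$.
	Let $F_1$ equal $f_1$ on $E_2$ and $f_2$ on $E_1$.
	It has the required form by \eqref{eq:mobius}.
	Suppose $F_k$ is given.
	For each $\gamma$ of length $k$, with last letter in $N_i$, replace $F_k$ on $E_c(\gamma)$ by
	$$\sigma'(\gamma)\,f_{3-i}\,\sigma(\gamma)^{-1}.$$
	This changes neither the image of $E_c(\gamma)$ nor the values on its frontier.
	By Lemmas \ref{lem:patch} and \ref{lem:nested}, the resulting map $F_{k+1}$ is a homeomorphism.
	It has the required form, again by \eqref{eq:mobius}.

	For $m\geq k$, the map $F_m$ takes $E_c(\gamma)$ onto $E_{c'}(\gamma)$ whenever $|\gamma|=k$, and it agrees with $F_k$ outside these half-spaces.
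	By Lemma \ref{lem:nested}, both $F_k$ and $F_k^{-1}$ converge uniformly.
	So $F=\lim F_k$ is a homeomorphism.

	It remains to check equivariance.
	Let
	$$X_i=\Hbar^n\smallsetminus\bigcup_{w\in N_i}\sigma(w)(E_i\smallsetminus\Pi).$$
	We claim that $F=\sigma'(\gamma)f_i\,\sigma(\gamma)^{-1}$ on $\sigma(\gamma)X_i$ for every $\gamma\in H$.
	Both the set and the formula depend only on the coset $\gamma N_i$.
	So we may assume that $\gamma$ is trivial, of length $0$, or has last letter in $N_{3-i}$.
	The formula then holds for $F_{|\gamma|+1}$ by definition, and later steps do not change the values on $\sigma(\gamma)X_i$.
	This proves the claim.

	Thus $F$ is equivariant on the union of the sets $\sigma(\gamma)X_i$.
	A point outside this union lies in $E_c(\gamma)$ for arbitrarily long $\gamma$, so it is a limit of points on the walls $\sigma(\gamma)\Pi$.
	Hence the union is dense, and $F$ is equivariant everywhere.
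\end{proof}

Proposition \ref{prop:uniform} and Theorem \ref{thm:top} give the first two parts of Theorem \ref{mainthm}.

\section{Quasisymmetric conjugacy criterion}

We now show that the translation lengths determine $c$, in a way that survives quasisymmetric conjugacy.

Fix $w\in N\smallsetminus\{1\}$.
Since $N$ is normal in $G$, the element $w_h=g^hwg^{-h}$ lies in $N$ for each $h\in\Z$.
It is a copy of $w$ at height $h\chi(g)$ in the cyclic cover.
Let $w_h^{(i)}$ be the corresponding element of $N_i$, and put
$$r_{h,k}=w_h^{(1)}w_k^{(2)}\in H .$$

\begin{lemma}\label{lem:length}
	Fix $c$.
	The lengths $\ell(\sigma_c(r_{h,k}))$ are bounded on a set of pairs $(h,k)$ if and only if $|b_0h-ck|$ is bounded on that set.
\end{lemma}
\begin{proof}
	Let $T_s$ be the dilation $x\mapsto e^{4s}x$, which commutes with $\iota$ and preserves $E_1$ and $E_2$.
	Put $u_0=\rho_{b_0}(w)$ and $v_0=\iota\rho_c(w)\iota$.
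	Then $\sigma_c(r_{h,k})=uv$, where
	$$u=T_{b_0h}\,u_0\,T_{b_0h}^{-1},\qquad v=T_{ck}\,v_0\,T_{ck}^{-1}.$$
	So $uv$ is conjugate to $u_0T_sv_0T_s^{-1}$, where $s=ck-b_0h$.
	If $s$ is bounded, these isometries lie in a compact set, and their translation lengths are bounded.

	For the converse, note that the half-spaces $v^{-1}E_2$ and $uE_1$ are disjoint by \eqref{eq:pingpong}.
	The isometry $uv$ maps the complement of the first onto the interior of the second.
	So its axis crosses the boundary of the first at a point $x$, and crosses the boundary of the second at $uv(x)$.
	Hence
	$$\ell(uv)\geq d(v^{-1}E_2,\,uE_1)=d\left(T_{ck}\,v_0^{-1}E_2,\ T_{b_0h}\,u_0E_1\right).$$
	The compact sets $v_0^{-1}E_2$ and $u_0E_1$ miss $\Pi$, so they miss $0$ and $\infty$.
	Thus $\bigl|\log|x|\bigr|\leq R$ on both of them, for some $R$ independent of $h$ and $k$.
	The function $\log|x|$ is $1$-Lipschitz on $\HH^n$.
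	Therefore $\ell(uv)\geq4|b_0h-ck|-2R$.
\end{proof}

The following invariant plays the part of the set of satisfied relations used in \cite{kv,leary}.

\begin{definition}
	Let $\Gamma$ be a Kleinian group and $\alpha\colon H\to\Gamma$ an isomorphism.
	Define
	$$\mathcal S(\Gamma,\alpha)=\left\{s>0\ \middle|\ \sup_{h\in\N}\ell\left(\alpha(r_{h,\lfloor sh\rfloor})\right)<\infty\right\}.$$
\end{definition}

By Lemma \ref{lem:length}, we have $\mathcal S(\Gamma_c,\sigma_c)=\{b_0/c\}$.

\begin{lemma}\label{lem:invariant}
	Let $\alpha\colon H\to\Gamma$ be an isomorphism onto a Kleinian group.
	Suppose there is a quasisymmetric homeomorphism $f\colon\Lambda(\Gamma_c)\to\Lambda(\Gamma)$ with $f\sigma_c(\gamma)=\alpha(\gamma)f$ for all $\gamma\in H$.
	Then $\mathcal S(\Gamma,\alpha)=\{b_0/c\}$.
\end{lemma}
\begin{proof}
	Consider the cross-ratio
	$$[\xi_1,\xi_2,\xi_3,\xi_4]=\frac{|\xi_1-\xi_3|\,|\xi_2-\xi_4|}{|\xi_1-\xi_4|\,|\xi_2-\xi_3|}.$$
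	A quasisymmetric map and its inverse are quasi-M\"obius \cite{vaisalaqm}.
	This means that there is a homeomorphism $\eta$ of $[0,\infty)$ such that $f$ and $f^{-1}$ take quadruples with cross-ratio $t$ to quadruples with cross-ratio at most $\eta(t)$.

	Let $\phi$ be loxodromic, with repelling and attracting fixed points $\phi^-$ and $\phi^+$.
	Moving these points to $0$ and $\infty$ shows that $[\phi^-,\phi^+,\phi\xi,\xi]=e^{\ell(\phi)}$ for every other $\xi\in S^{n-1}$.

	For $\gamma\neq1$, the isometry $\sigma_c(\gamma)$ is loxodromic.
	Since $f$ conjugates the dynamics on the limit sets, $\alpha(\gamma)$ is also loxodromic, and $f$ matches their repelling and attracting fixed points.
	Taking $\xi\in\Lambda(\Gamma_c)$, we obtain
	$$e^{\ell(\alpha(\gamma))}\leq\eta\left(e^{\ell(\sigma_c(\gamma))}\right)\qquad\text{and}\qquad e^{\ell(\sigma_c(\gamma))}\leq\eta\left(e^{\ell(\alpha(\gamma))}\right).$$
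	So the same subsets of $H$ have bounded translation length under $\alpha$ and under $\sigma_c$.
\end{proof}

Now fix a Kleinian group $\Gamma$.
It is countable and $H$ is finitely generated, so there are at most countably many isomorphisms $\alpha\colon H\to\Gamma$.
Suppose that $\Gamma_c$ and $\Gamma$ are quasisymmetrically conjugate on their limit sets.
Then Lemma \ref{lem:invariant} gives $\mathcal S(\Gamma,\alpha)=\{b_0/c\}$ for one of these isomorphisms.
Each $\alpha$ accounts for at most one value of $c$, so only countably many values occur.

This establishes the last part of Theorem \ref{mainthm}.

\section{Surface groups in dimension five}

In this section, the quantity that varies with the height is an angle of rotation.

Choose a pseudo-Anosov homeomorphism of a closed orientable surface whose action on first homology has infinite order.
One example is a lift of an Anosov map to a branched cover of the torus.
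By Thurston's hyperbolisation theorem \cite{otal}, its mapping torus is hyperbolic.
So we have a torsion-free cocompact lattice $S\rtimes\langle t\rangle<\Isom^+(\HH^3)$, where $S$ is the surface group.

Call $m\in\operatorname{Hom}(S,\R)$ {\em bounded} if the sequence $m(t^h\gamma t^{-h})$, $h\in\Z$, is bounded for every $\gamma\in S$.
The bounded classes form a linear subspace.
It is a proper subspace, because an invertible integer matrix with bounded powers has finite order.
Fix a class $u$ which is not bounded.

We use the Klein model $\Hbar^5=\{(x,\zeta)\in\R^3\times\mathbb C\mid|x|^2+|\zeta|^2\leq1\}$.
The subgroup $\Isom^+(\HH^3)$ acts on $x$ through the Klein model of $\HH^3$ and multiplies $\zeta$ by a positive function of $x$.
It commutes with the rotations $R_\theta(x,\zeta)=(x,e^{i\theta}\zeta)$.
For $s\in\R$, define
$$\tau_s\colon S\to\Isom^+(\HH^5),\qquad\tau_s(\gamma)=R_{su(\gamma)}\,\gamma .$$
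The translation lengths do not depend on $s$, so each $\tau_s$ is faithful and uniformly proper.
Each has limit set $S^2=\{|x|=1\}$, and they all act in the same way on it.

\begin{proposition}\label{prop:surfacetop}
	Each $\tau_s$ is conjugate to $\tau_0$ by a homeomorphism of $\Hbar^5$.
\end{proposition}
\begin{proof}
	Integrating a closed $1$-form that represents $u$ gives a continuous function $\Theta\colon\HH^3\to\R$ with $\Theta(\gamma x)=\Theta(x)+u(\gamma)$ for $\gamma\in S$.
	The map $(x,\zeta)\mapsto(x,e^{is\Theta(x)}\zeta)$ conjugates $\tau_0$ to $\tau_s$ on $\Hbar^5\smallsetminus S^2$.
	Since $\zeta\to0$ as $|x|\to1$, this map and its inverse extend continuously by the identity on $S^2$.
\end{proof}

\begin{proposition}\label{prop:surfaceqc}
	Fix $s$.
	There are at most countably many $s'$ for which some quasiconformal homeomorphism $f$ of $S^4$ satisfies $f\tau_s(\gamma)=\tau_{s'}(\gamma)f$ for all $\gamma\in S$.
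\end{proposition}
\begin{proof}
	Such an $f$ fixes the attracting fixed point of each non-trivial element of $S$, so it is the identity on $S^2$.
	It therefore preserves $Y=S^4\smallsetminus S^2$.
	We identify $Y$ with $\HH^3\times S^1$ using the coordinates $x$ and $\omega=\zeta/|\zeta|$.
	Let $\epsilon=\pm1$ be the action of $f$ on $\pi_1(Y)=\Z$.
	Then there is a continuous function $\Psi\colon Y\to\R$ with
	$$\omega(f(y))=e^{i\Psi(y)}\,\omega(y)^{\epsilon}.$$
	By equivariance, $\Psi(\tau_s(\gamma)y)-\Psi(y)$ is congruent to $(s'-\epsilon s)u(\gamma)$ modulo $2\pi$.
	As $Y$ is connected, this difference is a constant $m(\gamma)$.
	So $m$ is a homomorphism, and
	$$m=(s'-\epsilon s)u+2\pi k\qquad\text{for some }k\in\operatorname{Hom}(S,\Z).$$

	We claim that $m$ is bounded.
	Fix $\gamma\in S$, a point $o\in\HH^3$, and a closed ball $K\subset\HH^3$ containing $o$ and $\gamma o$.
	The maps $t^{-h}ft^h$ all have the same dilatation and fix $S^2$ pointwise.
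	Quasiconformal homeomorphisms of a sphere which fix three given points and have dilatation at most a given constant form a compact family of homeomorphisms \cite{vaisala}.
	So our maps are equicontinuous, and they carry $K\times S^1$ into a fixed compact subset of $Y$.
	Since $t$ preserves $\omega$, we have
	$$e^{i\Psi(t^hy)}=\omega(t^{-h}ft^h(y))\,\omega(y)^{-\epsilon},$$
	and these functions of $y$ are equicontinuous on $K\times S^1$.
	This set is a compact connected manifold with boundary, so the oscillation of $\Psi$ on $t^hK\times S^1$ is bounded independently of $h$.
	The point $(t^ho,1)$ and its image under $\tau_s(t^h\gamma t^{-h})$ both lie in $t^hK\times S^1$.
	Hence $m(t^h\gamma t^{-h})$ is bounded, as claimed.

	The bounded classes form a subspace that does not contain $u$.
	So each of the countably many pairs $(\epsilon,k)$ allows at most one value of $s'$.
\end{proof}

Finally, suppose that the groups $\tau_{s'}(S)$ and $\tau_s(S)$ are quasiconformally conjugate.
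Then the representation $\tau_{s'}$ is quasiconformally conjugate to $\tau_s\circ\alpha$ for one of the countably many automorphisms $\alpha$ of $S$.
For fixed $s$ and $\alpha$, all such $\tau_{s'}$ are quasiconformally conjugate to one another, so Proposition \ref{prop:surfaceqc} leaves countably many values of $s'$.
The groups $\tau_s(S)$ therefore fall into uncountably many quasiconformal conjugacy classes.
Together with Proposition \ref{prop:surfacetop}, this proves Theorem \ref{surfacethm}.

\end{document}
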